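\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\Uc}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
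\newcommand{\eps}{\varepsilon}

\title{Polynomial-time Tensor Decomposition from Any Efficient Equation for Tensor Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An equation for rank $R$ is a nonzero polynomial that vanishes on all tensors of rank at most $R$. Efficiently computable equations are the algebraic natural proofs of rank lower bounds. The best algorithms for decomposing generic tensors start from particular equations, given by minors of matrices, and rely on the structure of those matrices.

We show that no such structure is needed. Any efficient equation for rank $R$ in the format $n\times n\times n$ yields a polynomial-time algorithm that decomposes generic tensors of rank up to $R-3n$ and certifies that its output is unique. In the format $k\times n\times n$ with $1\ll k\ll n$, the algorithm reaches $(1-o(1))R$. At every fixed order, polynomial-size circuits reach a constant fraction of $R$.

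Conversely, algebraic decomposition algorithms yield efficient equations. Thus generic three-way tensors of superlinear rank can be decomposed efficiently in the algebraic circuit model if and only if superlinear rank has efficient equations.
\end{abstract}

\tableofcontents

\section{Introduction}

A decomposition of a tensor writes it as a sum of rank-one terms, and the rank is the least number of terms needed. From order three onward, short decompositions are typically unique. This is what allows tensor methods to recover the parameters of latent-variable models. A generic $n\times n\times n$ tensor of rank $r$ has a unique decomposition for $r$ up to order $n^2$ \cite{CO}. Efficient algorithms reach only $r=O(n)$, and Bhaskara, Charikar, Moitra and Vijayaraghavan \cite{BCMV} asked how far the gap between uniqueness and computation can be closed.

The known algorithms are each built around a rank lower bound. Jennrich's algorithm \cite{LRA} works with slices and reaches $r=n$. Koiran \cite{Koiran} uses commutators and reaches $4n/3$. Sivan \cite{Sivan} uses a skew-symmetric matrix to which each term contributes rank two. That algorithm handles every decomposition satisfying the Kruskal or Lovitz--Petrov condition \cite{Kruskal,LP}, which generically allows about $3n/2$ terms. Kothari, Moitra and Wein \cite{KMW} use the Koszul flattenings of \cite{LO} and reach $(2-\eps)n$, the current record.

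Linear flattenings, that is, matrices depending linearly on the tensor, have no more to offer. Sharpening \cite{EGOW}, Lovitz \cite{Lovitz} proved that the linear flattening method gives no equation beyond rank $2n-2$. Nonlinear methods are now being developed \cite{DM}. To our knowledge, however, there has been no general way to turn a new lower bound into an algorithm. The framework of \cite{KS,GKS} requires a linear rank method, together with nondegeneracy conditions that are proved case by case. In \cite{KMW}, detecting the rank is treated as an easier task than decomposition. For Boolean circuits, on the other hand, natural proofs are known to yield learning algorithms \cite{CIKK}. This raises the question:
\begin{center}
\emph{Does every efficiently computable equation for tensor rank yield a decomposition algorithm?}
\end{center}
We prove that it does, with a small loss in the rank.

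The gradient of an equation supplies one bilinear form that vanishes on all the unknown terms. Adding random terms to the input supplies more. Our main technical result is a structure theorem for spaces of forms obtained in this way. It implies that $3n$ added terms already produce \emph{every} such form, whichever equation we start from. An eigendecomposition then separates the terms.

\subsection{Main results}

Fix a format $n_1\times\cdots\times n_m$ with $m\ge3$, and let $\sigma_R$ be the Zariski closure of the complex tensors of rank at most $R$. An \emph{equation for rank $R$} is a nonzero polynomial $f$ that vanishes on $\sigma_R$. Its \emph{size} is the size of an arithmetic circuit computing it. Its \emph{multiplicity} is the least $e$ such that some partial derivative of order $e$ does not vanish identically on $\sigma_R$.

We call a family of equations \emph{efficient} if size and multiplicity are polynomial in the number of tensor entries. Since $e\le\deg f$, this includes all equations of polynomial size and degree. These are the algebraic natural proofs of \cite{FSV,GKSS}.

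\paragraph{Computational model.}
As in \cite{Sivan}, algorithms perform exact arithmetic over $\mathbb R$, may find the roots of a univariate polynomial, and sample from absolutely continuous distributions. A property holds \emph{generically} if it fails only inside a proper algebraic subset. A \emph{generic rank-$r$ tensor} is a sum of $r$ rank-one terms with generic factors.

\begin{theorem}[Main theorem]\label{thm:main}
Let $f$ be an equation for rank $R$ in the format $k\times n\times n$, of multiplicity $e$, given by a real circuit of size $s$. Let $r\ge n$, and suppose that
\begin{enumerate}
\item[(i)] $k=n$ and $r\le R-3n$, or
\item[(ii)] $8/\eps\le k\le\eps^2n/64$ and $r\le(1-\eps)R$, for some $0<\eps<1$.
\end{enumerate}
There is a randomized algorithm that, given the circuit, $R$, $r$ and a generic rank-$r$ tensor, recovers its $r$ terms with probability one in $\operatorname{poly}(n,s,e)$ time.
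\end{theorem}

Ranks below $n$ are covered by Jennrich's algorithm. Like the algorithms of \cite{KMW,Sivan}, ours certifies its answer.

\begin{corollary}[Polynomial-time certification]\label{cor:cert}
Run the algorithm of Theorem~\ref{thm:main} on an arbitrary tensor. With probability one, it either aborts or returns the unique rank decomposition of that tensor.
\end{corollary}

The theorem applies to any matrix $M(\T)$ whose dimensions, and the size and degree of whose entries, are polynomial. If $M$ has smaller maximal rank on $\sigma_R$ than on the whole space, one of its minors is an efficient equation. Neither linearity nor additivity of the rank is required, so the non-additive flattenings left open in \cite{KMW} are covered. Applied to a constant number of slices, part (ii) also derives the $(2-\eps)n$ algorithm of \cite{KMW} from their rank detection theorem alone.

To state a converse, we formalize algorithms whose only non-rational step is one call to root finding. A \emph{decomposer for rank $r$ with $\ell$ terms} is an arithmetic circuit with divisions. On a generic rank-$r$ tensor $\T$, it outputs a monic polynomial $\chi$ of degree $\ell$ and vector polynomials $a^{(1)},\dots,a^{(m)}$ such that
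\[
\T=\sum_{\chi(\theta)=0}a^{(1)}(\theta)\otimes\cdots\otimes a^{(m)}(\theta).
\]
It is \emph{exact} if $\ell=r$. In the next two statements, circuits may use complex constants.

\begin{corollary}[Equivalence]\label{cor:equiv}
In the format $n\times n\times n$, let $r=r(n)\ge n$ be smaller than the rank of a generic tensor. Each statement implies the next.
\begin{enumerate}
\item There are efficient equations for rank $r+3n$.
\item There are polynomial-size exact decomposers for rank $r$.
\item There are polynomial-size decomposers for rank $r$ with fewer terms than the rank of a generic tensor.
\item There are efficient equations for rank $r$.
\end{enumerate}
\end{corollary}

In particular, if generic decomposition is hard at rank $r$, then no algebraic natural proof shows that a tensor has rank above $r+3n$. Hardness of a search problem thus implies a natural proofs barrier. The equivalence persists at higher orders.

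\begin{theorem}[Higher orders]\label{thm:order}
Fix $m\ge3$ and consider $m$-way tensors of format $n\times\cdots\times n$. Efficient equations for rank $R$ yield polynomial-size exact decomposers for every rank $r\le R/4^m$. Conversely, polynomial-size exact decomposers for a rank $r$ below that of a generic tensor yield efficient equations for rank $r$.
\end{theorem}

These results are unconditional reductions, but they do not by themselves raise the record of $(2-\eps)n$. They show that it would be raised by any efficient equation for rank $(5+\eps)n$, or by one for rank $(2+\eps)n$ that reads only $o(n)$ slices. Equations of polynomial degree exist up to rank $\Omega(n^2)$ \cite{KV}, so the only obstacle is the cost of evaluating them.

\paragraph{Relation to earlier methods.}
Hyperplanes tangent to $\sigma_R$ are a classical tool for proving uniqueness; see \cite{CO}. Our last step finds rank-one matrices in a subspace and is a variant of the method of \cite{DeL,JLV}; see also \cite{DWW}. We use the stationarity argument of \AA dlandsvik \cite{Adl}, in the form developed by Blomenhofer and Casarotti \cite{BC}. The new ingredient is the locality theorem, Theorem~\ref{thm:local}.

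\paragraph{Organization.}
Section~\ref{sec:prelim} passes from equations to forms vanishing on the terms. Section~\ref{sec:dec} gives the algorithm and proves Theorem~\ref{thm:main}. Section~\ref{sec:converse} proves the converse, Section~\ref{sec:unique} proves uniqueness, and Section~\ref{sec:order} treats higher orders. Section~\ref{sec:digest} discusses the geometry. Two standard lemmas are proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
All geometry is over $\mathbb C$. Real points are Zariski dense, so generic statements apply to generic real inputs. Write $\A^{(j)}=\mathbb C^{n_j}$, with $n_j\ge2$, and
\[
X=\bigoplus_{j=1}^m\A^{(j)},\qquad G=\prod_{j=1}^m\GL(\A^{(j)}),\qquad N=\prod_{j=1}^m n_j.
\]
For $p=(a^{(1)},\dots,a^{(m)})\in X$ and $E\subseteq[m]$, let $p^E=\bigotimes_{j\in E}a^{(j)}$. All $G$-modules are finite-dimensional and rational, and hence completely reducible.

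\paragraph{Problem setup.}
Fix a nonempty set of modes $E$. For $\bp=(p_1,\dots,p_t)\in X^t$, put
\[
\V=\bigotimes_{j\in E}\A^{(j)},\qquad
\T(\bp)=\sum_{i=1}^t p_i^{[m]},\qquad
\Pi(\bp)=\langle p_1^E,\dots,p_t^E\rangle\subseteq\V.
\]
The $G$-module $\V$ is irreducible. We write
\[
D=\dim\V,\qquad h=\lceil\sqrt D\,\rceil.
\]
Rank-one tensors span $\V$, so $\dim\Pi(\bp)=\min(t,D)$ for generic $\bp$. Our aim is to compute $\Pi(\bp)$ from $\T(\bp)$.

\subsection{Annihilators}

\begin{definition}[Annihilator]
An \emph{$(R,E)$-annihilator} is a polynomial map $\phi$ from tensors to $\V^*$, not identically zero on $\sigma_R$, such that $\phi(\T(\bp))$ vanishes on $\Pi(\bp)$ for every $\bp\in X^R$.
\end{definition}

An annihilator can exist only if $R<D$.

\begin{lemma}[Annihilators from equations]\label{lem:ann}
Let $f$ be an equation for rank $R$ of size $s$ and multiplicity $e$. Choose a generic tensor $\mathcal S$ and a generic $y\in\A^{(m)}$. Let $F(\T)$ be the coefficient of $\lambda^{e-1}$ in $f(\T+\lambda\mathcal S)$, and define
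\[
\langle\phi(\T),v\rangle=\langle\nabla F(\T),v\otimes y\rangle.
\]
Then $\phi$ is an $(R,[m-1])$-annihilator of size $\operatorname{poly}(s,e,N)$.
\end{lemma}

\begin{proof}
By the definition of $e$, the polynomial $F$ vanishes on $\sigma_R$, while its derivative in the direction $\mathcal S$ does not. Hence $\phi$ is nonzero on $\sigma_R$ for generic $y$. Differentiate the identity $F(\T(\bp))=0$ with respect to the last factor of $p_i$, in the direction $y$. This gives $\langle\phi(\T(\bp)),p_i^{[m-1]}\rangle=0$. To compute $F$, run the circuit on power series modulo $\lambda^e$. The chain rule then gives a circuit for $\nabla F$.
\end{proof}

\subsection{Sums of generic subspaces}

\begin{lemma}[Stationarity, after \cite{Adl,BC}]\label{lem:stat}
Let $q\mapsto\Uc(q)$ be a rational map from $X$ to the $\delta$-dimensional subspaces of a space $\Z$, with $\delta\ge1$. For generic $q_1,q_2,\dots$, let
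\[
d_t=\dim\sum_{i\le t+1}\Uc(q_i)-\dim\sum_{i\le t}\Uc(q_i).
\]
\begin{enumerate}
\item Suppose that no fixed nonzero vector lies in $\sum_{i\le\tau}\Uc(q_i)$ for generic $q_1,\dots,q_\tau$. Then $d_t\ge\min(\delta,\tau+1-t)$ for all $t\le\tau$.
\item Suppose that $\Z$ is an irreducible $G$-module and $\Uc(gq)=g\,\Uc(q)$. Then a generic sum of $r\le(\dim\Z)/\delta-\delta$ of these subspaces is direct.
\end{enumerate}
\end{lemma}

The proof is in the Appendix.

\section{Decomposition from an equation}\label{sec:dec}

An annihilator accepts $R$ terms, and the input has only $r$. We are free to choose the other $R-r$ terms, and to change bases. Section~\ref{sec:padding} defines the subspace cut out by the resulting forms. Section~\ref{sec:alg} gives the algorithm. Section~\ref{sec:locality} proves that this subspace is $\Pi(\bp)$.

\subsection{Padding}\label{sec:padding}

Fix an $(R,E)$-annihilator $\phi$.

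\begin{definition}[Padded kernel]\label{def:W}
For $0\le t\le R$ and $\bp\in X^t$, let $\W(\bp)\subseteq\V$ be the common kernel of the forms
\begin{equation}\label{eq:forms}
v\longmapsto\bigl\langle\phi\bigl(g\,\T(\bp,\bq)\bigr),gv\bigr\rangle,
\qquad g\in G,\quad\bq\in X^{R-t}.
\end{equation}
\end{definition}

These forms are polynomial in $(\bp,\bq,g)$. The following properties are immediate.
\begin{enumerate}
\item[(W1)] $\W(\bp)$ depends only on $t$ and $\T(\bp)$, and $\W(g\bp)=g\W(\bp)$.
\item[(W2)] $\W(\bp)\subseteq\W(\bp,\bq)$ for every $\bq\in X^\tau$ with $\tau\le R-t$. Moreover, $\W(\bp)$ is the intersection of these spaces as $\bq$ ranges over any dense open subset of $X^\tau$.
\item[(W3)] $\Pi(\bp)\subseteq\W(\bp)$, and $\W(\bp)\ne\V$ for generic $\bp$.
\end{enumerate}
Let $w_t=\dim\W(\bp)$ for generic $\bp\in X^t$, and let $\delta_t=w_{t+1}-w_t$. A generic $q^E$ lies in $\W(\bp,q)$ but not in $\W(\bp)$. Therefore
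\begin{equation}\label{eq:budget}
\delta_t\ge1\quad(0\le t<R),\qquad\sum_{t<R}\delta_t<D.
\end{equation}

Once $\Pi(\bp)$ is known, the terms can be separated.

\begin{lemma}[Spectral separation]\label{lem:sep}
Suppose that $1\in E$, write $\V=\A^{(1)}\otimes\V'$, and let $r\le D/2-n_1$. For generic $\bp\in X^r$, set
\[
\Pi'=\bigl(\A^{(1)}\otimes\Pi(\bp)\bigr)\cap\bigl(S^2\A^{(1)}\otimes\V'\bigr).
\]
For a covector $x$ on $\A^{(1)}$, let $\kappa_x:\Pi'\to\Pi(\bp)$ be contraction of the first factor with $x$. For generic $x,x'$, the map $\kappa_x$ is bijective, and $\kappa_{x'}\kappa_x^{-1}$ has distinct eigenvalues with eigenvectors $p_1^E,\dots,p_r^E$.
\end{lemma}

\begin{proof}
Write $p_i^E=a_i\otimes v_i$. The tensor $\sum_i y_i\otimes a_i\otimes v_i$ lies in $\Pi'$ exactly when $\sum_i(y_i\wedge a_i)\otimes v_i=0$. The spaces $(\A^{(1)}\wedge a_i)\otimes v_i$ have dimension $n_1-1$. They lie in the irreducible module $\bigwedge^2\A^{(1)}\otimes\V'$, of dimension $(n_1-1)D/2$. Their sum is direct by Lemma~\ref{lem:stat}(2). Thus each $y_i$ is a multiple of $a_i$, and the tensors $a_i\otimes p_i^E$ form a basis of $\Pi'$. The eigenvalues are $x'(a_i)/x(a_i)$, which are generically distinct.
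\end{proof}

\subsection{The decomposition algorithm}\label{sec:alg}

For three-way tensors, call the modes $\A,\B,\Cc$, of dimensions $k,n,n$. We take $E=\{1,2\}$, so $\V=\A\otimes\B$ and $D=kn$. The algorithm rests on the following statement, proved in Section~\ref{sec:locality}.

\begin{proposition}[Span recovery]\label{prop:span}
Suppose that $r\ge n$ and that (i) or (ii) of Theorem~\ref{thm:main} holds. For every $(R,\{1,2\})$-annihilator and generic $\bp\in X^r$, we have $\W(\bp)=\Pi(\bp)$.
\end{proposition}

\begin{algorithm}[H]
\caption{Rank decomposition from an equation}\label{alg}
\textbf{Input:} A circuit for an equation $f$ for rank $R$, an integer $r$, and a tensor $\T$.
\begin{enumerate}
\item Sample a tensor $\mathcal S$ and a sum $\T_0$ of $R$ random rank-one tensors. Expand $f(\T_0+\lambda\mathcal S)$ up to its first nonzero coefficient, and let $e$ be its index. Construct $\phi$ as in Lemma~\ref{lem:ann}.
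\item Repeat $D$ times: sample $g\in G$ and $\bq\in X^{R-r}$, and compute the form
\[
v\longmapsto\bigl\langle\phi\bigl(g(\T+\T(\bq))\bigr),gv\bigr\rangle.
\]
\item Compute the common kernel $\W$ of these forms, and $\W'=(\A\otimes\W)\cap(S^2\A\otimes\B)$.
\item Sample $x,x'\in\A^*$. Check that $\dim\W=r$ and that $\kappa_x:\W'\to\W$ is bijective. Set $\Phi=\kappa_{x'}\kappa_x^{-1}$.
\item Check that $\Phi$ has $r$ distinct real eigenvalues, with rank-one eigenvectors $a_i\otimes b_i$.
\item Solve $\T=\sum_i a_i\otimes b_i\otimes c_i$ for the $c_i$. Check that a solution exists and that all $c_i\ne0$.
\end{enumerate}
\textbf{Output:} The terms $a_i\otimes b_i\otimes c_i$. Abort if any check fails.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Correctness:} With probability one, Step 1 finds the multiplicity and produces an annihilator. Let $\T=\T(\bp)$ with $\bp$ generic. The forms \eqref{eq:forms} depend polynomially on $(g,\bq)$, so a random one lies outside any given proper subspace of their span with probability one. Hence $D$ samples span them all. By Proposition~\ref{prop:span}, Step 3 computes $\W=\Pi(\bp)$.

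A generic $2\times n\times n$ tensor has rank $n$. So $\sigma_{n\lceil k/2\rceil}$ is the whole space, and $R<n(k+1)/2$. Either hypothesis then gives $r\le n(k+1)/2-3n\le D/2-k$. By Lemma~\ref{lem:sep}, Steps 4 and 5 find the matrices $p_i^E$ up to scaling. These are linearly independent, so Step 6 recovers the terms.

\textbf{Time complexity:} The algorithm evaluates a circuit of size $\operatorname{poly}(n,s,e)$ at $D$ points. Apart from this, it performs linear algebra in dimension at most $n^3$ and finds the roots of one polynomial of degree $r$.
\end{proof}

\subsection{Locality}\label{sec:locality}

We return to an arbitrary $(R,E)$-annihilator. The first step is to find a place where $\W$ grows linearly.

\begin{lemma}[Plateau]\label{lem:plateau}
Suppose that $r+3h\le R$. There are integers $J$ and $\delta$, with $r+3\le J\le r+2h$ and $1\le\delta<h$, such that the following hold.
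\begin{enumerate}
\item $\delta_{J-3}=\delta_{J-2}=\delta_{J-1}=\delta$, and $\delta_t\ge\delta$ whenever $J-3\le t\le R-h$.
\item For generic $\bp\in X^{J-3}$, generic $q_1,q_2,q_3\in X$, and every $L\subseteq[3]$,
\[
\W\bigl(\bp,(q_l)_{l\in L}\bigr)/\W(\bp)=\bigoplus_{l\in L}\W(\bp,q_l)/\W(\bp).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $t\le R-2$ and a generic $\bp\in X^t$. Consider the subspaces $\W(\bp,q)/\W(\bp)$ of $\V/\W(\bp)$, which have dimension $\delta_t$. A sum of $\tau$ of them is contained in $\W(\bp,q_1,\dots,q_\tau)/\W(\bp)$. By (W2), Lemma~\ref{lem:stat}(1) therefore applies with $\tau=R-t$. It gives
\begin{equation}\label{eq:mono}
\delta_{t+1}\ge d_1\ge\min(\delta_t,R-t),\qquad d_2\ge\min(\delta_t,R-t-1).
\end{equation}
In particular, $\min(\delta_t,h)$ is nondecreasing for $t\le R-h$.

Consider the $2h$ indices $r\le t<r+2h$. If each value below $h$ occurred at most twice among these $\delta_t$, their sum would be at least $2(1+\dots+h)>D$. This contradicts \eqref{eq:budget}. So some $\delta<h$ occurs at three consecutive indices $J-3,J-2,J-1$, which proves (1).

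At $t=J-3$, Equation~\eqref{eq:mono} gives $d_1=d_2=\delta$. Hence the sum in (2) is direct. It is contained in the left side, and both sides have dimension $|L|\delta$.
\end{proof}

A priori, $\W(\bp)$ may depend on all the terms jointly in an arbitrary way. A plateau forces it to be assembled from subspaces that each depend on a single term.

\begin{theorem}[Locality]\label{thm:local}
Let $J,\delta$ be as in Lemma~\ref{lem:plateau}. There are a $G$-module $\Y$ containing $\V$ and subspaces $\F(p)\subseteq\Y$ of dimension $\delta$, defined for all $p\in X$ with nonzero factors. The space $\F(p)$ depends only on $p^{[m]}$ and satisfies $\F(gp)=g\F(p)$. For generic $\bp\in X^J$:
\begin{enumerate}
\item the sum $\F(p_1)+\dots+\F(p_J)$ is direct;
\item $\W(\bp)=\V\cap\bigl(\F(p_1)+\dots+\F(p_J)\bigr)$;
\item $\Y=\V+\F(p_1)+\dots+\F(p_{J-1})$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $K$ be the field of rational functions of $\bp\in X^J$. For $L\subseteq[J]$, let $\I_L\subseteq\V^*\otimes K$ be the space of forms vanishing on $\W\bigl((p_i)_{i\notin L}\bigr)$. Explicitly, it is the $K$-span of the coefficients of \eqref{eq:forms}, viewed as a polynomial in $(g,\bq)$. Thus $\I_L$ increases with $L$ and is spanned by vectors that do not involve $(p_l)_{l\in L}$. If $\partial$ is a partial derivative in a coordinate of $p_l$, it follows that
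\begin{equation}\label{eq:deriv}
\partial\I_L\subseteq\I_{L\cup\{l\}}.
\end{equation}
Dualizing Lemma~\ref{lem:plateau}(2) gives
\begin{equation}\label{eq:free}
\I_L/\I_\emptyset=\bigoplus_{i\in L}\I_{\{i\}}/\I_\emptyset\qquad\text{for }|L|\le3,
\end{equation}
where each summand has dimension $\delta$.

\textbf{Gluing.} Let $\M$ be the direct sum of $\I_{\{1\}},\dots,\I_{\{J\}}$ with the $J$ copies of $\I_\emptyset$ identified. Let $\M_L$ be the subspace generated by $\I_\emptyset$ and the $\I_{\{i\}}$ with $i\in L$. By construction,
\begin{equation}\label{eq:M}
\M/\M_\emptyset=\bigoplus_{i=1}^J\M_{\{i\}}/\M_\emptyset.
\end{equation}
The inclusions define a $K$-linear map $\pi:\M\to\V^*\otimes K$. By \eqref{eq:free}, it maps $\M_L$ isomorphically onto $\I_L$ whenever $|L|\le3$.

\textbf{Derivatives lift to $\M$.} Let $\partial$ be a partial derivative in $p_l$. For $v\in\M_{\{i\}}$, define $\widetilde\partial v$ as the unique element of $\M_{\{i,l\}}$ that $\pi$ maps to $\partial\pi v$. It exists by \eqref{eq:deriv}. If $v\in\M_\emptyset$, this element lies in $\M_{\{l\}}$ and does not depend on $i$. So $\widetilde\partial$ extends additively to $\M$. It obeys the Leibniz rule, and
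\[
\pi\widetilde\partial=\partial\pi,\qquad\widetilde\partial\M_L\subseteq\M_{L\cup\{l\}}.
\]
These lifts commute. Indeed, if $\partial'$ is a partial derivative in $p_{l'}$ and $v\in\M_{\{i\}}$, then $[\widetilde\partial,\widetilde{\partial'}]v$ lies in $\M_{\{i,l,l'\}}\cap\ker\pi=0$.

For $|L|\le2$, call $v$ \emph{$L$-constant} if it lies in some $\M_{L\cup\{i\}}$ and $\pi v$ does not involve $(p_l)_{l\in L}$. The $L$-constant vectors span $\M$. Since $\pi$ is injective on $\M_{L\cup\{i\}}$, they are killed by all lifted derivatives in $(p_l)_{l\in L}$.

\textbf{A constant basis.} We claim that $\M$ has a basis killed by all lifted derivatives. Suppose that a basis $B$, written as a row, is killed by those in $p_1,\dots,p_{l-1}$. For each partial derivative $\partial$ in $p_l$, write $\widetilde\partial B=B\Gamma_\partial$. Since the lifts commute, the matrices $\Gamma_\partial$ do not involve $p_1,\dots,p_{l-1}$.

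Choose an invertible matrix $Y$ over $K$ such that $BY$ consists of $\{l\}$-constant vectors. Then $\partial Y+\Gamma_\partial Y=0$ for all these $\partial$. Specialize $p_1,\dots,p_{l-1}$ to generic constants. This turns $Y$ into an invertible matrix $Y_0$ that solves the same equations. The basis $BY_0$ is killed by the lifted derivatives in $p_1,\dots,p_l$, and the claim follows by induction.

Let $\M^0$ be the $\mathbb C$-span of the final basis. It is the common kernel of all lifted derivatives, and
\[
\M=\M^0\otimes K,\qquad\pi(\M^0)\subseteq\V^*.
\]
The subspace $\M_{[J]\setminus\{i\}}$ is preserved by the derivatives in every $p_l$ with $l\ne i$. Such a derivative must kill its reduced echelon basis, since the result has zeros in all pivot positions. Hence $\M_{[J]\setminus\{i\}}$ is a subspace of $\M^0$ that depends rationally on $p_i$ alone.

\textbf{Symmetries.} The group $G$ acts on $\V^*\otimes K$ by $(gv)(\bp)=g\,v(g^{-1}\bp)$, preserving each $\I_L$. It therefore acts on $\M$. Conjugation by $g$ takes each lifted derivative to a constant linear combination of lifted derivatives, so $G$ preserves $\M^0$. In the constant basis, the matrix of $g$ is a rational function of $(g,\bp)$, defined for each $g$ at generic $\bp$, and independent of $\bp$. So $\M^0$ is a rational $G$-module. The map $\pi:\M^0\to\V^*$ is equivariant and nonzero, hence onto.

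Next consider a substitution that exchanges $p_i$ and $p_l$, or that rescales the factors of $p_i$ by scalars with product one. By (W1), it permutes the spaces $\I_L$, so it acts on $\M$ compatibly with $\pi$. It fixes every $\{i,l\}$-constant vector. An element of $\M^0$, expanded in a basis of such vectors, has coefficients not involving $p_i$ or $p_l$. So the substitution fixes $\M^0$ pointwise.

It follows that the spaces $\M_{[J]\setminus\{i\}}$ are the values at $p_i$ of a single rational map, which depends only on $p_i^{[m]}$. This map is $G$-equivariant. It is therefore defined on the whole dense orbit of $G$ in $X$, which consists of the points with nonzero factors.

\textbf{Dualizing.} Let $\Y=(\M^0)^*$, which contains $\V$ via $\pi^*$, and let $\F(p_i)=\M_{[J]\setminus\{i\}}^\perp$. By \eqref{eq:M}, these spaces have dimension $\delta$, are independent, and satisfy $\sum_{i\notin L}\F(p_i)=\M_L^\perp$. This gives (1). Statement (2) is dual to $\pi(\M_\emptyset)=\I_\emptyset$. Statement (3) is dual to $\ker\pi\cap\M_{\{J\}}=0$.
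\end{proof}

Fix a $G$-equivariant projection $\Y\to\V$, and let $\Uc(p)$ be the image of $\F(p)$. Then $\dim\Uc(p)\le\delta$ and $\Uc(gp)=g\,\Uc(p)$.

\begin{corollary}[Dichotomy]\label{cor:dich}
One of the following holds.
\begin{enumerate}
\item[(a)] $\Uc(p)\subseteq\langle p^E\rangle$. In this case $\W(\bp)=\Pi(\bp)$ for every $t\le J$ and generic $\bp\in X^t$.
\item[(b)] For some $j\in E$ and all $p$, the space $\Uc(p)$ contains $\A^{(j)}\otimes p^{E\setminus\{j\}}$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\Uc(p)\subseteq\langle p^E\rangle$, then projecting Theorem~\ref{thm:local}(2) to $\V$ gives $w_J\le J$. By \eqref{eq:budget}, $w_t\le t$ for all $t\le J$. Now (W3) gives (a).

Otherwise, take $u\in\Uc(p)\setminus\langle p^E\rangle$, and extend each factor $a^{(j)}$ of $p$ to a basis. Some basis tensor $\bigotimes_l z_l$ with $z_j\ne a^{(j)}$ for some $j$ has a nonzero coefficient in $u$. In each mode $l$, the space $\Uc(p)$ is preserved by the invertible maps that fix $a^{(l)}$. It is therefore preserved by their linear span, which consists of all maps sending $a^{(l)}$ into $\langle a^{(l)}\rangle$.

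Let $y\in\A^{(j)}$. Send $z_j$ to $y$, send $z_l$ to $a^{(l)}$ for $l\ne j$, and send all other basis vectors to zero. This maps $u$ to a nonzero multiple of $y\otimes p^{E\setminus\{j\}}$. Equivariance gives (b) for all $p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:span}]
\textbf{Case (i).} Here $h=n$, so Lemma~\ref{lem:plateau} applies and $\dim\Uc(p)\le\delta<n$. This excludes alternative (b).

\textbf{Case (ii).} Here $\eps n\ge64k$, so $h\le\eps n/8+1\le\eps R/6$, and Lemma~\ref{lem:plateau} applies. At least $R-r-3h\ge\eps R/2$ of the increments are at least $\delta$. By \eqref{eq:budget} and Theorem~\ref{thm:local}(3),
\begin{equation}\label{eq:small}
\delta<\frac{2kn}{\eps R}\le\frac{2k}{\eps}<n-1,\qquad
\dim\Y\le kn+R\delta<\frac{3kn}{\eps}<\frac{n^2}{2}.
\end{equation}

Let $p=(a,b,c)$. The stabilizer of $b$ in $\SL(\B)$ preserves $\F(p)$ and is generated by conjugates of $\SL_{n-1}$. The group $\SL_{n-1}$ has no nontrivial representation of dimension below $n-1$. So this stabilizer fixes $\F(p)$ pointwise, and so does the stabilizer of $c$ in $\SL(\Cc)$.

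A vector in an irreducible $\GL(\B)$-module that is fixed by the first stabilizer is a highest weight vector. If it is nonzero, the module is $S^\beta\B\otimes\det^d$ and the vector is a multiple of $b^\beta$. Decompose $\Y$ into irreducible summands. Then $\F(p)$ has nonzero components only in summands
\[
\Z\otimes\bigl(S^\beta\B\otimes{\det}^d\bigr)\otimes\bigl(S^\gamma\Cc\otimes{\det}^{d'}\bigr),
\]
and these components lie in $\Z\otimes b^\beta\otimes c^\gamma$. By \eqref{eq:small}, $\beta+\gamma\le1$. Let $\alpha$ be the degree with which scalars in $\GL(\A)$ act on $\Z$.

Consider the elements $(t_1I,g,g')\in G$ with $gb=t_2b$, $g'c=t_3c$ and $t_1t_2t_3=1$. They fix $a\otimes b\otimes c$, so they preserve $\F(p)$. They act on $\Z\otimes b^\beta\otimes c^\gamma$ by the character
\[
t_1^\alpha t_2^\beta t_3^\gamma(\det g)^d(\det g')^{d'}.
\]
This character equals $t_1t_2$ exactly when $d=d'=0$ and $(\alpha,\beta,\gamma)=(1,1,0)$. Let $\Y_0$ be the sum of the summands of this type, and $\Y_1$ the sum of all others. Separating characters gives
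\[
\F(p)=(\F(p)\cap\Y_0)\oplus(\F(p)\cap\Y_1).
\]

A summand $\Z\otimes\B$ of $\Y_0$ has $\dim\Z<3k/\eps\le k\binom{k-1}{2}$. By Lemma~\ref{lem:rep}, $\Z\cong\A$. Hence $\Y_0=\A\otimes\B\otimes\mathbb C^\mu$ for some $\mu$, and $\F(p)\cap\Y_0\subseteq\A\otimes b\otimes\mathbb C^\mu$.

Suppose that $\F(p)\cap\Y_0$ is not contained in $a\otimes b\otimes\mathbb C^\mu$. Applying endomorphisms of $\A$ that kill $a$, as in Corollary~\ref{cor:dich}, we find $z\ne0$ with $\A\otimes b\otimes z\subseteq\F(p)$. By equivariance, $\A\otimes b_i\otimes z\subseteq\F(p_i)$ for every $i$. Since $J>n$, this contradicts Theorem~\ref{thm:local}(1).

By Schur's lemma, the projection to $\V$ kills $\Y_1$ and acts on $\Y_0$ through a linear form on $\mathbb C^\mu$. Thus $\Uc(p)\subseteq\langle a\otimes b\rangle$, and alternative (a) holds.
\end{proof}

\section{Decomposition algorithms yield equations}\label{sec:converse}

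\begin{claim}\label{claim:converse}
Suppose that $\sigma_\ell$ is not the whole space. A decomposer of size $s$ for rank $r$ with $\ell$ terms yields an equation for rank $r$ of size $\operatorname{poly}(s,N)$ and multiplicity one.
\end{claim}

\begin{proof}
Let $\Psi(\T)$ be the sum of the $\ell<N$ terms described by the output. Its entry at $(i_1,\dots,i_m)$ is the trace of $\prod_j a^{(j)}_{i_j}$ evaluated at the companion matrix of $\chi$. So $\Psi$ is a rational map with a circuit of size $\operatorname{poly}(s,N)$. It is defined at a generic $\T_0\in\sigma_r$ and restricts to the identity on $\sigma_r$.

The image of $\Psi$ lies in $\sigma_\ell$, so its Jacobian is singular wherever it is defined. Hence some coordinate of $\T-\Psi(\T)$ has nonzero differential at $\T_0$. Keep a numerator and a denominator at every gate. This writes that coordinate as $f/f_0$, where $f$ has polynomial size and $f_0(\T_0)\ne0$. Then $f$ vanishes on $\sigma_r$ and $\nabla f(\T_0)\ne0$.
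\end{proof}

\begin{claim}\label{claim:circuit}
Suppose that an annihilator of size $s$ has $\W(\bp)=\Pi(\bp)$ for generic $\bp\in X^r$, and that $r\le D/2-n_j$ for some $j\in E$. Then there is an exact decomposer for rank $r$ of size $\operatorname{poly}(s,N)$.
\end{claim}

\begin{proof}
Fix $D$ generic choices of $(g,\bq)$ and generic $x,x'$. Gaussian elimination, with the pivots used on a generic input, gives a circuit for a basis of $\Pi(\bp)$. It also gives the operator $\Phi=\kappa_{x'}\kappa_x^{-1}$ of Lemma~\ref{lem:sep}, taken in mode $j$. Let $\chi$ be its characteristic polynomial.

The spectral projector at a root $\theta$ is $\operatorname{adj}(\theta I-\Phi)/\chi'(\theta)$. Applying it to the modes $E$ of $\T$ isolates one term. The factors of this term are its fibers through the first entry, after dividing one fiber by the $(m-1)$st power of that entry. Generically all these divisors are nonzero at every root. So the computation can be carried out on polynomials modulo $\chi$.
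\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
Lemma~\ref{lem:ann}, Proposition~\ref{prop:span} and Claim~\ref{claim:circuit} show that (1) implies (2). The bound $r\le D/2-n$ was checked in the proof of Theorem~\ref{thm:main}. Statement (2) is a special case of (3), and Claim~\ref{claim:converse} shows that (3) implies (4).
\end{proof}

\section{Uniqueness proof}\label{sec:unique}

\begin{proof}[Proof of Corollary~\ref{cor:cert}]
Step 1 produces an annihilator with probability one, independently of the input. Suppose that Algorithm~\ref{alg} does not abort. Let
\[
\T=\sum_l a'_l\otimes b'_l\otimes c'_l
\]
be any decomposition with at most $r$ terms, all nonzero. The identity defining an annihilator holds for all tuples, including those with zero terms. Hence every form computed in Step 2 vanishes on each $a'_l\otimes b'_l$.

Thus $a'_l\otimes b'_l\in\W$ and $a'_l\otimes a'_l\otimes b'_l\in\W'$. Since $\kappa_x$ is injective, $x(a'_l)\ne0$, so $a'_l\otimes b'_l$ is an eigenvector of $\Phi$. It is therefore proportional to one of the $a_i\otimes b_i$.

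The $r$ matrices $a_i\otimes b_i$ are independent and all $c_i$ are nonzero, so each of them must occur. Consequently each occurs exactly once, and the two decompositions have the same terms.
\end{proof}

\section{Higher-order tensors}\label{sec:order}

Let all modes have dimension $n$. Alternative (b) of Corollary~\ref{cor:dich} is no longer excluded by dimension. When it occurs, we use it to remove a mode.

\begin{lemma}[Descent]\label{lem:descent}
Let $\phi$ be an $(R,E)$-annihilator of size $s$, and let $\rho$ be an integer with $5h\le\rho\le R/4$. Either $\W(\bp)=\Pi(\bp)$ for every $t\le\rho$ and generic $\bp\in X^t$, or for some $j\in E$ there is a $(\rho,E\setminus\{j\})$-annihilator of size $\operatorname{poly}(s,N)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:plateau} with $r=\rho$, so that $J\le\rho+2h$. Alternative (a) gives the first conclusion. Assume (b).

Let $\bq\in X^{J-1}$ and $p\in X$ be generic. By Theorem~\ref{thm:local}(3), each element of $\F(p)$ is the sum of some $v\in\V$ and an element of $\sum_l\F(q_l)$. By Theorem~\ref{thm:local}(2), $v\in\W(\bq,p)$. Projecting to $\V$ gives
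\begin{equation}\label{eq:puncture}
\Uc(p)\subseteq\W(\bq,p)+\sum_{l<J}\Uc(q_l).
\end{equation}

Now take a generic $\bp\in X^\rho$, and put $t=\rho+J-1$. By Lemma~\ref{lem:plateau}(1),
\[
\dim\W(\bp,\bq)^\perp=D-w_t\ge(R-h-t+1)\delta\ge(2\rho-3h+2)\delta>J\delta.
\]
So some nonzero form vanishes on $\W(\bp,\bq)$ and on every $\Uc(q_l)$. By \eqref{eq:puncture} and (W2), it vanishes on every $\Uc(p_i)$, and hence on $\A^{(j)}\otimes p_i^{E\setminus\{j\}}$.

To compute such a form, fix $\bq$. At most $D$ of the forms \eqref{eq:forms}, with fixed generic parameters, give a basis of $\W(\bp,\bq)^\perp$ for generic $\bp$. They are polynomial in $\T(\bp)$. Vanishing on the fixed spaces $\Uc(q_l)$ is a linear system with fewer equations than unknowns. Apply Cramer's rule to a largest minor that is not identically zero on $\sigma_\rho$. This gives a polynomial solution of size $\operatorname{poly}(s,N)$ that is not identically zero on $\sigma_\rho$. Contracting its mode $j$ with a generic vector gives the annihilator.
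\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
The converse is Claim~\ref{claim:converse}. For the forward direction, we may assume $n\ge8$.

If $r\le n^{(m-1)/2}$, no equation is needed. Take $|E|=\lceil m/2\rceil$, and view $\T$ as a matrix whose rows are indexed by the modes in $E$. Its column space is $\Pi(\bp)$. Since $r\le D/\sqrt n\le D/2-n$, the construction in Claim~\ref{claim:circuit} applies.

Otherwise, start with the $(R,[m-1])$-annihilator of Lemma~\ref{lem:ann}. Apply Lemma~\ref{lem:descent} repeatedly, with
\[
\rho=4^{m-1}r,\ 4^{m-2}r,\ \dots,\ 16r.
\]
Each application is valid, because $16r\ge5\lceil n^{(m-1)/2}\rceil\ge5h$. If the second alternative occurred all $m-2$ times, we would obtain an annihilator on a single mode for rank $16r>n$. This is impossible.

So the first alternative occurs at some stage. At that stage $D>4\rho\ge64r$, so $r\le D/2-n$. Claim~\ref{claim:circuit} gives the decomposer. Its size is polynomial because $m$ is fixed.
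\end{proof}

\section{Digest: a geometric perspective}\label{sec:digest}

\subsection{Jennrich's algorithm}

When $r\le n$, the slices of a generic $\T=\sum_i a_i\otimes b_i\otimes c_i$ span $\Pi=\langle a_i\otimes b_i\rangle$. An eigendecomposition then finds the terms. When $r>n$, the slices give only $n$ of the $r$ dimensions of $\Pi$. By Lemma~\ref{lem:sep}, this is the only difficulty. Once $\Pi$ is known, a spectral step works at every rank below about $n^2/2$.

\subsection{A comparison to our algorithm}

Our algorithm approaches $\Pi$ from outside. Each padded input is a point of $\sigma_R$, and the equation supplies one hyperplane tangent to $\sigma_R$ at that point. We know nothing about how this hyperplane is chosen, and the proof uses only symmetry.

The padding and the unknown terms are interchangeable. Hence the increments $\delta_t$ cannot decrease while they are small. Their sum is below $n^2$, so they cannot keep growing for long. Where they stall, the effect of one term can be identified consistently as the other terms move. Three equal increments are what make the lifted derivatives commute, and so make this identification independent of the path taken. Each term is then responsible for a fixed subspace $\Uc(p)$, invariant under its stabilizer. In $\mathbb C^n\otimes\mathbb C^n$, the only nonzero such subspace of dimension below $n$ is the line through $a\otimes b$.

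\paragraph{The additive loss.}
Some linear loss is unavoidable for this algorithm if all ranks are allowed. The determinant of a slice is an equation for rank $n-1$. Its padded kernel is $\sum_i(a_i\otimes\B+\A\otimes b_i)$, which is larger than $\Pi$ already for $r=1$. We do not know whether the loss $3n$ can be reduced to $o(n)$ for cubic tensors with $r\ge n$. Theorem~\ref{thm:main}(ii) shows that the relative loss is negligible when one mode is shorter.

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:stat}]
For generic points, let $\mathcal N_t=\Uc(q_0)\cap\sum_{1\le i\le t}\Uc(q_i)$. Then $\dim\mathcal N_t=\delta-d_t$ and $\mathcal N_t\subseteq\mathcal N_{t+1}$.

Suppose that $\mathcal N_t=\mathcal N_{t+1}$ with $t\le\tau$. The right side is symmetric in $q_1,\dots,q_{t+1}$, and the left side does not depend on $q_{t+1}$. So this space depends only on $q_0$. It then lies in a generic sum of $\tau$ subspaces, and by hypothesis it is zero. Hence, if $\mathcal N_t\ne0$, the chain $\mathcal N_t\subset\dots\subset\mathcal N_{\tau+1}$ is strict, and $d_t\ge\tau+1-t$. This proves (1).

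For (2), take $\tau=\lceil(\dim\Z)/\delta\rceil-1$. The vectors lying in a generic sum of $\tau$ subspaces form a submodule. It is proper, and hence zero. By (1), $d_t=\delta$ for all $t<r$.
\end{proof}

\begin{lemma}[Small representations]\label{lem:rep}
Let $k\ge3$, and let $\Z$ be an irreducible $\GL_k$-module on which $tI$ acts as multiplication by $t$. Then $\Z\cong\mathbb C^k$ or $\dim\Z\ge k\binom{k-1}{2}$.
\end{lemma}

\begin{proof}
The highest weight $\lambda_1\ge\dots\ge\lambda_k$ has sum one. If it is not $(1,0,\dots,0)$, then $\lambda_1\ge1$ and $\lambda_k\le-1$. Its partial sums $P_i$ form a concave sequence with $P_{k-1}\ge2$. Also $P_2\ge2$: either $\lambda_2\ge1$, or $P_2\ge P_{k-1}$. Hence $\lambda$ dominates $(1,1,0,\dots,0,-1)$, which is therefore a weight of $\Z$. So are its $k\binom{k-1}{2}$ permutations.
\end{proof}

\end{document}
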